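\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\dd}{\partial}
\newcommand{\x}{\times}
\newcommand{\sm}{\setminus}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}
\title[Contact deformations of foliations]{Conformal symplectic geometry and contact deformations of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a taut codimension one foliation of a closed manifold of dimension at least five can be smoothly deformed into contact structures if and only if its tangent bundle admits a complex structure. Nothing is assumed about the holonomy, and the deformation can end at any overtwisted contact structure homotopic to the foliation. Without tautness, the foliation is still a $C^\infty$ limit of contact structures. The proof creates holonomy by an arbitrarily small non-integrable perturbation, and uses this holonomy to build exact conformal symplectic structures on the leaves.
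\end{abstract}

\maketitle

\section{Introduction}

An \emph{exact conformal symplectic structure} is a Liouville form with coefficients in a flat line bundle. On small open sets it is an ordinary Liouville form, but going around a loop may multiply it by a constant. Conformal symplectic structures were studied by Vaisman \cite{Va} and Banyaga \cite{Ba}, and we follow the account of Chantraine and Murphy \cite{CM}. Unlike Liouville forms, exact ones abound on closed manifolds. By work of Eliashberg--Murphy \cite{EM} and Bertelson--Meigniez \cite{BM}, they exist on every closed almost complex manifold with non-zero first Betti number.

Concretely, such a structure is given by a closed $1$-form $\eta$ and a $1$-form $\lambda$ such that $d_\eta\lambda=d\lambda-\eta\wedge\lambda$ is non-degenerate. Its contactisation \cite{CM} carries the contact form $dz-z\eta-\lambda$. The form $dz-z\eta$ defines a foliation, and replacing $\lambda$ by $t\lambda$ deforms that foliation into contact structures. More generally, let $\FF=\ker\alpha$ be a foliation, with $d\alpha=\eta\wedge\alpha$. If $d_\eta\lambda$ is non-degenerate on the leaves, then $\alpha+t\lambda$ is contact for small $t>0$. This is called a \emph{linear deformation}. By a \emph{contact deformation} of $\FF$ we mean any family of hyperplane fields $\xi_t$, smooth on $M\x[0,1]$, with $\xi_0=T\FF$ and $\xi_t$ contact for $t>0$.

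In dimension three, Eliashberg and Thurston \cite{ET} proved that every oriented foliation except the product foliation of $S^2\x S^1$ is a $C^0$ limit of contact structures. They also showed that foliations with enough holonomy deform linearly. Some hypothesis is needed for deformations, since linear foliations of $T^3$ without closed leaves have none \cite{Vo}.

The hope of deforming taut foliations in higher dimensions is one of the motivations for conformal symplectic geometry; see the introduction of \cite{BCS}. (A foliation is \emph{taut} if every leaf meets a closed transversal.) The closest earlier result is that of Bertelson and Meigniez \cite{BM}. They construct linear deformations of taut foliations with enough linear holonomy on manifolds with \emph{non-empty boundary}, and point out that their method does not seem to reach closed manifolds. On closed manifolds there are families of examples, obtained from round connected sums \cite{GT} and from open books; see also \cite{AW,CG,GY} for confoliations in high dimensions.

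Linear deformations cannot give a general answer. By Stokes' theorem, a closed leaf with trivial linear holonomy rules them out. This already excludes every fibration over the circle. Our main theorem says that, for taut foliations, the only obstruction to a contact deformation is the topological one. All hyperplane fields below are smooth and cooriented.

\begin{thm}\label{thm:main}
Let $\FF$ be a taut codimension one foliation of a closed connected manifold $M$ of dimension $2n+1\geq5$. Let $\xi$ be any overtwisted contact structure homotopic to $T\FF$ as a hyperplane field. Then $\FF$ has a contact deformation $\xi_t$ with $\xi_1=\xi$.
\end{thm}

\begin{thm}\label{thm:limit}
Let $M$, $\FF$ and $\xi$ be as above, but do not assume that $\FF$ is taut. Then $T\FF$ is a $C^\infty$ limit of contact structures isotopic to $\xi$.
\end{thm}

By \cite{BEM}, such a $\xi$ exists whenever $T\FF$ admits a complex structure. Conversely, a contact structure close to $T\FF$ is isomorphic to it as a vector bundle. This gives the following.

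\begin{coro}
On a closed manifold of dimension at least five, a taut codimension one foliation has a contact deformation if and only if its tangent bundle admits a complex structure. The same condition characterizes the codimension one foliations which are $C^\infty$ limits of contact structures.
\end{coro}

For example, the product foliations of $S^6\x S^1$ and $\C P^2\x S^1$ have contact deformations. Note also that in dimension three contact structures close to a taut foliation are tight \cite{ET}. Theorem \ref{thm:main} shows that this fails in higher dimensions for every taut foliation that can be approximated at all, even in the $C^\infty$ topology. Our method produces no tight structures, and we do not know whether tautness can be dropped from Theorem \ref{thm:main}.

The deformations we construct start as $\alpha+t\gamma+O(t^\infty)$. The term $t\gamma$ destroys integrability near some submanifolds of codimension two, and creates holonomy of size $t$ around them. This resembles the holes of Thurston \cite{Th} and Meigniez \cite{Me}, but our holes are never filled by a foliation. For $n\geq2$ they can be placed so that they do not affect the contact condition. The main step is then to show that arbitrarily small holonomy along \emph{two} loops suffices to close off both a convex and a concave overtwisted boundary. The idea of closing off a boundary with holonomy comes from the solid tori of \cite{BM}, which use one loop with large holonomy.

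The paper is organized as follows. Section \ref{sec:def} introduces the structures we work with and explains how to glue them. Section \ref{sec:h} recalls the $h$-principles we use. Section \ref{sec:blocks} constructs the convex and the concave block, and Section \ref{sec:proof} proves the two theorems.

\section{Main definitions}\label{sec:def}

Throughout, $n\geq2$, $z$ is the coordinate on $S^1$, and $\omega_0$ is the standard symplectic form of $\R^{2n}$. Unless stated otherwise, foliations have codimension one and are transverse to the boundary. We identify nearby hyperplane fields by projection along a transverse line field.

\subsection{Conformal Liouville foliations.}

Let $\FF=\ker\alpha$ be a foliation of a compact manifold of dimension $2n+1$, and write $d\alpha=\eta\wedge\alpha$. The form $\eta$ is closed on the leaves. A $1$-form $\mu$ is a \emph{Liouville form} for $\FF$ if $d_\eta\mu$ is non-degenerate on the leaves. This depends only on the restriction of $\mu$ to the leaves. Since $d_\eta\alpha=0$, the form $\beta=\alpha+\delta\mu$ satisfies
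\begin{equation}\label{eq:linear}
\beta\wedge d\beta^n=\beta\wedge(d_\eta\beta)^n=\delta^n(\alpha+\delta\mu)\wedge(d_\eta\mu)^n .
\end{equation}
So if $\mu$ is Liouville, then $\beta$ is contact for all small $\delta>0$.

The pairs $(\alpha,\mu)$ and $(e^f\alpha,e^f\mu)$ are regarded as equivalent. When $\alpha=dz$, a Liouville form is a family $\lambda_z$ of ordinary Liouville forms. In another transverse coordinate $\tilde z=g(z)$, the same structure is given by
\begin{equation}\label{eq:gauge}
\tilde\lambda_{g(z)}=g'(z)\,\lambda_z .
\end{equation}

The \emph{Liouville vector field} $Z$ is the leafwise vector field with $\iota_Zd_\eta\mu=\mu$ on the leaves. A boundary component is \emph{convex} if $Z$ points outward along it, and \emph{concave} if $Z$ points inward. In both cases $\mu$ defines a contact structure on each leaf of the boundary foliation.

\subsection{Virtual Liouville structures.}

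Let $W$ be a compact $(2n+1)$-manifold with $\dd W=\dd_-W\sqcup\dd_+W$. Either part may be empty.

\begin{definition}
A \emph{Liouville family} on $W$ is a smooth family of pairs of $1$-forms $(\alpha_h,\mu_h)$, $0<h\leq h_0$, with $\alpha_h$ nowhere zero, such that:
\begin{enumerate}
\item for some continuous function $\delta_0>0$, the form $\alpha_h+\delta\mu_h$ is contact whenever $0<\delta\leq\delta_0(h)$;
\item near $\dd W$, $\ker\alpha_h$ is a foliation and $\mu_h$ is a Liouville form for it, with $\dd_+W$ convex and $\dd_-W$ concave.
\end{enumerate}
A \emph{virtual Liouville structure} on a hyperplane field $\zeta=\ker\alpha$ is a Liouville family such that $\alpha_h=\alpha+h\gamma$ for a $1$-form $\gamma$ vanishing near $\dd W$, and such that the leafwise contact structure on $\dd W$ is independent of $h$.
\end{definition}

A Liouville form for a foliation, with convex or concave boundary components, is an example with $\gamma=0$.

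\begin{lem}\label{lem:deform}
If $W$ is closed and $\ker\alpha$ has a virtual Liouville structure, then there is a family of $1$-forms $\alpha+h\gamma+\delta(h)\mu_h$ which is smooth on $W\x[0,h_0]$, equal to $\alpha$ for $h=0$, and contact for $h>0$.
\end{lem}

\begin{proof}
Let $(\chi_k)$ be a locally finite partition of unity on $(0,h_0]$ with compact supports. Choose $\e_k>0$ such that $\e_k\leq\delta_0$ on the support of $\chi_k$, and such that $\e_k\chi_k(h)\mu_h$ has $C^k$ norm at most $2^{-k}$ on $W\x[0,h_0]$. Take $\delta=\sum\e_k\chi_k$.
\end{proof}

A \emph{formal structure} on $(W,\zeta)$ is a non-degenerate $2$-form $\omega$ on $\zeta$, together with a section $Z$ of $\zeta$ along $\dd W$ pointing outward on $\dd_+W$ and inward on $\dd_-W$. It induces a leafwise almost contact structure $(\iota_Z\omega,\omega)$ on $\dd W$. In the same way, up to homotopy, a formal structure on a foliated collar $T\x[0,1]$ amounts to a path of leafwise almost contact structures on $T$.

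A virtual Liouville structure determines a formal structure up to homotopy relative to the boundary. It is the form $d\beta$ on $\ker\beta$, where $\beta=\alpha_h+\delta\mu_h$ with $h$ and $\delta$ small. A formal structure is \emph{realizable} if its relative homotopy class arises in this way. Relative homotopies are always allowed to rescale the forms.

\begin{lem}\label{lem:glue}
Let $W=W_1\cup_TW_2$, where $T$ is a union of components of $\dd_+W_1$ and of $\dd_-W_2$. Let $\alpha_h$ be a family of forms on $W$, and let $(\alpha_h,\mu^i_h)$ be a Liouville family on $W_i$. Suppose that the two induced families of leafwise contact structures on $T$ are homotopic. Then there is a Liouville family $(\alpha_h,\mu_h)$ on $W$ which, away from an arbitrarily small neighborhood of $T$, is given by $\mu_h^1$ on $W_1$ and by $c(h)\mu_h^2$ on $W_2$, for some $c(h)>0$.
\end{lem}

\begin{proof}
We omit $h$, since all choices can be made smoothly in it. The Liouville flows give collars of $T$ on the two sides. Using a defining form pulled back from $T$, the leafwise forms on these collars are $e^ra_0$ for $r\leq0$, and $e^ra_1$ for $r\geq1$. Here $a_0$ and $a_1$ are leafwise contact forms on $T$. Join them by a path $a_r$ of leafwise contact forms, constant near its ends, and insert $T\x[0,1]$ with the form $e^{k(r)}a_r$. On the leaves,
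\[
\big(d_\eta(e^{k}a_r)\big)^n=ne^{nk}\,dr\wedge(k'a_r+\dot a_r)\wedge(d_\eta a_r)^{n-1}.
\]
This is a volume form if $k'$ is positive, and large where $a_r$ varies. Take $k=r$ near $0$ and $k=r+\log c$ near $1$. Absorb the inserted cylinder by a leafwise diffeomorphism supported near $T$. Condition (1) holds in the modified region by \eqref{eq:linear}, and elsewhere by hypothesis.
\end{proof}

The resulting formal structure is the concatenation of the two given ones and of the path $\ker a_r$. In particular, a formal structure on $W$ which is realizable on $W_1$ and on $W_2$ is realizable. Because of the factor $c$, several pieces must be glued in the order of the flow, without forming a cycle.

\subsection{Creating holonomy.}

The next lemma lets us switch holonomy on across a collar.

\begin{lem}\label{lem:hole}
Let $a$ be a contact form on $Y^{2n-1}$. Let $\theta_1,\dots,\theta_m$ be closed $1$-forms on $Y$ with disjoint supports and $\theta_i\wedge da^{n-1}=0$. Then, for all functions $G_i(r,z)$ and all $\delta>0$, the form
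\[
\beta=dz-\sum_iG_i(r,z)\,\theta_i+\delta\lambda,\qquad\lambda=e^ra,
\]
on $Y\x[0,1]\x S^1$ satisfies $\beta\wedge d\beta^n=\delta^n\,dz\wedge d\lambda^n$. In particular it is contact.
\end{lem}

\begin{proof}
Near a given point only one term $G\theta$ is present, and
\[
d\beta^n=\delta^nd\lambda^n-n\delta^{n-1}\,dG\wedge\theta\wedge d\lambda^{n-1}.
\]
By hypothesis $\theta\wedge d\lambda^{n-1}$ is a multiple of $\theta\wedge dr\wedge a\wedge da^{n-2}$. So the second term is divisible by each of $dz$, $\theta$ and $a$, and its product with $\beta$ vanishes. Finally $\theta\wedge d\lambda^n=\lambda\wedge d\lambda^n=0$, as these are $(2n+1)$-forms on $Y\x[0,1]$.
\end{proof}

Where the $G_i$ do not depend on $r$, the form $dz-\sum G_i\theta_i$ defines a foliation, and $\lambda$ is a Liouville form for it by \eqref{eq:linear}. If this holds near both ends, then $r=0$ is concave and $r=1$ is convex.

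Let $Y\subset\R^{2n}$ be a closed hypersurface, with either coorientation. It inherits an almost contact structure from $\omega_0$. A subset $U\subset Y$ is a \emph{neck} if it is the image of the shell $\{1/2\leq|x|\leq1\}$ under an embedding $D^{2n-1}\to\R^{2n}$.

\begin{lem}\label{lem:neck}
Let $U_1,\dots,U_m\subset Y$ be disjoint necks with connected complement. There are an overtwisted contact form $a$ on $Y$, in the given almost contact class, and functions $f_i:U_i\to[0,1]$, equal to $0$ near one boundary sphere and to $1$ near the other, such that $df_i\wedge da^{n-1}=0$.
\end{lem}

\begin{proof}
The almost contact structure of $U_i$ extends over $D^{2n-1}$. It is therefore homotopic to the restriction of any contact structure on $D^{2n-1}$ inducing the right orientation. Take a Darboux ball and a transverse knot in it; this is where $n\geq2$ is needed. For a suitable contact form, the knot has a neighborhood $S^1\x\{|w|\leq3\epsilon\}$, $w\in\C^{n-1}$, in which the Reeb field generates the circle factor. Identify the Darboux ball with $D^{2n-1}$ in such a way that $\{|x|\leq1/2\}$ lies in $\{|w|<\epsilon\}$.

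Let $f_i$ be a function of $|w|$ which is $0$ for $|w|\leq\epsilon$ and $1$ for $|w|\geq2\epsilon$, extended by $1$. It is invariant under the Reeb flow, which is the required equation. Extend the contact form from the necks to $Y$ by Theorem \ref{thm:BEM}(1) below.
\end{proof}

\section{Overview of the overtwisted $h$-principles}\label{sec:h}

We state the four results on which the proof relies, together with two standard consequences.

\begin{thm}[{\cite[Theorems 1.1, 1.2, 1.6 and Corollary 1.4]{BEM}}]\label{thm:BEM}\leavevmode
\begin{enumerate}
\item Let $A\subset Y$ be a closed subset with non-empty connected complement, and consider structures which agree with a given contact structure near $A$. Every almost contact structure is homotopic to a contact structure which is overtwisted on $Y\sm A$. Every path of almost contact structures between two of the latter is homotopic, with fixed ends, to a path of contact structures. If an overtwisted disc in $Y\sm A$ is also fixed, the inclusion of contact structures into almost contact structures is a weak homotopy equivalence.
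\item Every contact ball embeds in every overtwisted contact manifold of the same dimension.
\item Consider a compact manifold with a foliation of any codimension and odd-dimensional leaves. Fix an \emph{overtwisted basis}: finitely many disjoint embedded families of overtwisted balls in the leaves, parametrized by compact transversals, which together meet every leaf. Among structures with this basis, the inclusion of leafwise contact structures into leafwise almost contact structures is a weak homotopy equivalence.
\end{enumerate}
\end{thm}

Part (3) applies to foliations depending on a parameter $h$, by treating $h$ as a transverse coordinate. For $h\in(0,h_0]$ one works over successive overlapping compact intervals. Paths constructed in a prescribed formal class are homotopic on the overlaps, again by (3), so they can be patched.

A \emph{formal contact embedding} is an equidimensional embedding, together with a homotopy of its differential, through bundle isomorphisms, to one which preserves the almost contact structures.

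\begin{lem}\label{lem:isotopy}
Let $(O,\xi)$ be a connected contact manifold containing an overtwisted disc $\Delta$, and let $N$ be a compact contact ball. A path of formal contact embeddings $e_t:N\to O\sm\Delta$, with $e_0$ and $e_1$ contact, is homotopic in $O$ with fixed ends to a path of contact embeddings.
\end{lem}

\begin{proof}
Write $e_t=F_t\circ e_0$, where $F_t$ is an isotopy with compact support in $O\sm\Delta$. The formal data deform the path $F_t^*\xi$, with fixed ends, into a path of almost contact structures constant near $e_0(N)$. By Theorem \ref{thm:BEM}(1) we can take this to be a path $\xi_t$ of contact structures. By the same theorem, $F_t^*\xi$ and $\xi_t$ are homotopic through paths of contact structures.

Gray's theorem gives an isotopy $k_t$, fixed near $e_0(N)$, with $k_t^*\xi_t=\xi$. Applied to the homotopy of paths, it deforms $F_tk_t$ with fixed ends into a contact isotopy. Compose this isotopy with $e_0$.
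\end{proof}

Write $\lambda_0=\sum(x_j\,dy_j-y_j\,dx_j)$ on $\C^k$.

\begin{thm}[\cite{CMP}]\label{thm:CMP}
If $a$ is an overtwisted contact form on a $3$-manifold $Y$, then $(Y\x\C^k,a+\lambda_0)$ is overtwisted. If $a$ is an overtwisted contact form on a closed manifold $Y$ of any dimension, then $(Y\x D^2_R,a+\lambda_0)$ is overtwisted when the radius $R$ is large.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{EM}}]\label{thm:EM}
Let $Q^{2n}$ be a connected almost symplectic cobordism between closed contact manifolds $\dd_-Q$ and $\dd_+Q$, each of which has an overtwisted component. Then the almost symplectic structure is homotopic, relative to the boundary, to a Liouville cobordism structure.
\end{thm}

\begin{lem}\label{lem:arc}
In Theorem \ref{thm:EM}, one can arrange that given disjoint arcs from $\dd_-Q$ to $\dd_+Q$ are, after an isotopy with fixed ends, trajectories of the Liouville field.
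\end{lem}

\begin{proof}
Let $\lambda$ be the Liouville form and $\ell$ one of the arcs. Make $\ell$ a trajectory near its ends, and add small spirals to it so that $\int_\ell\lambda=0$. Let $v$ be a non-vanishing tangent field of $\ell$, equal to $Z$ near the ends. The covector field $\iota_vd\lambda-\lambda$ along $\ell$ vanishes near the ends and has integral zero. It therefore equals $df$ along $\ell$, for a function $f$ supported near $\ell$ and away from $\dd Q$. Replace $\lambda$ by $\lambda+df$.
\end{proof}

To \emph{drill} along such a trajectory is to remove all the trajectories starting in a small open ball around its initial point.

\begin{thm}[{\cite[Theorem B]{BM}}]\label{thm:BM}
Let $\FF$ be a taut foliation of a compact manifold $W^{2n+1}$, all of whose leaves meet both $\dd_-W$ and $\dd_+W$. Then every leafwise non-degenerate $2$-form is homotopic to $d_\eta\mu$, where $\mu$ is a Liouville form for $\FF$ with $\dd_+W$ convex and $\dd_-W$ concave.
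\end{thm}

In \cite{BM} the form $\eta$ may be any leafwise closed form, and the names of the two boundaries are exchanged. We use no information about the contact structures which this theorem produces on $\dd W$.

\section{A convex and a concave block}\label{sec:blocks}

Let $V\subset\R^{2n}$ be a ball with two $1$-handles $D_i\x[0,1]$, and let $Y=\dd V$. Fix a sign $\e=\pm1$. Coorient $Y$ outward if $\e=1$, and inward if $\e=-1$. Apply Lemma \ref{lem:neck} to the necks $\dd D_i\x[0,1]$ to get $a$, $f_1$ and $f_2$. Extend $f_i$ over the $i$-th handle so that it is constant near each end. Then $\theta_i=df_i$, extended by zero, is a closed $1$-form on $V$. Let $\omega_V$ be obtained from $\omega_0$ by a homotopy near $Y$, so that it induces $\ker a$.

\begin{prop}\label{prop:block}
The formal structure $\omega_V$ on $(V\x S^1,\ker dz)$ is realizable, with convex boundary if $\e=1$ and concave boundary if $\e=-1$.
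\end{prop}

We will find positive functions $\p_1,\p_2$ on $S^1$ such that the foliation defined by
\begin{equation}\label{eq:susp}
\alpha_h=dz-h\big(\p_1(z)\theta_1+\p_2(z)\theta_2\big)
\end{equation}
has a suitable Liouville form for every small $h>0$. Its holonomy along the $i$-th handle is the time $h$ map $g_i$ of $\p_i\dd_z$.

The idea is as follows. The Liouville flow carries a contact ball around each handle. At every turn the ball and its contact form change monotonically, so they cannot close up. The holonomy also moves $z$ at every turn, which postpones the problem until $z$ has gone around the circle. On one short arc of $S^1$ we reset the ball by diverting it into the other handle. On that arc $\p_1$ and $\p_2$ have very different sizes, and by \eqref{eq:gauge} this pays for the diversion.

\subsection{Boxes.}

On $X=\R\x\C\x\C^{n-2}$, with coordinates $(t,x,p)$, put $\rho=|x|^2$, $\vartheta=\arg x$ and
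\[
a_X=\cos\rho\,dt+\sin\rho\,d\vartheta+\lambda_0(p).
\]
By Theorem \ref{thm:CMP} we can fix $R$ such that
\[
E=\{0<t<1,\ \rho<2\pi,\ |p|<R\}
\]
is overtwisted. For $0<w\leq1$, define smooth functions $\rho_w(\rho)$ and $F_w(\rho)>0$ by
\[
(w\cos\rho_w,\ \sin\rho_w)=F_w\cdot(\cos\rho,\ \sin\rho),\qquad\rho_w(0)=0 .
\]
Then $\rho_w$ is an odd diffeomorphism of $\R$ fixing $2\pi$. The map
\[
\sigma_{c,w}(t,x,p)=\big(c+wt,\ \sqrt{\rho_w/\rho}\;x,\ \sqrt{F_w}\;p\big)
\]
embeds $E$ in $\{c<t<c+w,\ \rho<2\pi,\ |p|<R\}$, and
\begin{equation}\label{eq:squeeze}
\sigma_{c,w}^*a_X=F_w\,a_X,\qquad w\leq F_w\leq1 .
\end{equation}
(This is the usual thinning of an invariant neighborhood of a convex hypersurface \cite{Gi}.)

Fix a smooth compact convex domain $N_1\subset\{|t|\leq1\}$ which contains the set $\{|t|\leq1,\ \rho\leq2\pi,\ |p|\leq R\}$. For $1\leq s\leq4$, let $N_s=sN_1$ be its Euclidean dilate. The set $\sigma_{s-w,w}(E)$ lies in $\Int N_s$, and it is disjoint from $N_{s'}$ when $s'\leq s-w$.

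Next remove three open balls from $S^{2n}$, and call the boundary spheres $S_0$, $S_1$, $S_2$. By Theorems \ref{thm:BEM}(1) and \ref{thm:EM}, the result is a Liouville cobordism between overtwisted spheres. We take it to go from $S_1\sqcup S_2$ to $S_0$ if $\e=1$, and in the opposite direction if $\e=-1$. Drill along two trajectories joining $S_1$ and $S_2$ to $S_0$.

We obtain a ball with corners $\Pi$, carrying a Liouville form $\lambda_\Pi$. Its boundary consists of two contact balls $B_i\subset S_i$, a contact manifold $O_0\cong S^{2n-2}\x[0,1]$ in $S_0$, and two cylinders of trajectories joining the spheres $\dd B_i$ to $\dd O_0$. By drilling thin tubes at suitable points, we ensure that $\Int O_0$ contains two disjoint overtwisted balls. Call one of them $B_0$. Using Theorem \ref{thm:BEM}(2), fix for $i=1,2$ a contact embedding $B_i\subset E$, and a contact embedding $e_i:N_4\to E\sm B_i$.

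Let $q=(s_1,w_1,s_2,w_2)\in([1,4]\x(0,1])^2$, and write $\sigma_i=\sigma_{s_i-w_i,w_i}$. Define a contact manifold
\[
O(q)=\big(N_{s_1}\sm\Int\sigma_1B_1\big)\cup O_0\cup\big(N_{s_2}\sm\Int\sigma_2B_2\big),
\]
where the pieces are glued by the Liouville flow near the two cylinders.

For two contact forms $b,b'$ defining the same cooriented structure, write $b\prec b'$ if $(b'/b)^\e>1$. Given $u_1,u_2>0$, choose $m>0$ so large that
\begin{equation}\label{eq:m}
\sigma_i^*(u_i^\e a_X)\prec m^\e\lambda_\Pi\quad\text{on }B_i,\quad i=1,2 .
\end{equation}
Then choose a contact form $b$ on $O(q)$ such that
\begin{equation}\label{eq:b}
u_i^\e a_X\prec b\quad\text{on }\Int N_{s_i}\sm\Int\sigma_iB_i,\qquad m^\e\lambda_\Pi\prec b\quad\text{on }O_0 .
\end{equation}
We also ask that the graphs of $b$ and $u_i^\e a_X$ meet transversely over $\dd N_{s_i}$.

Each inequality in \eqref{eq:m} and \eqref{eq:b} determines the region between two graphs in a symplectization. These regions and $(\Pi,m^\e\lambda_\Pi)$ fit together into a manifold $P$ with a Liouville form, which we call a \emph{box}. Up to collars, $P$ is obtained by attaching two balls to $\Pi$ along the discs $B_i$, so it is a ball. Its boundary has the faces $(N_{s_i},u_i^\e a_X)$ and $(O(q),b)$, with corners along $\dd N_{s_i}$. If $\e=1$, the Liouville field enters through the faces $N_{s_i}$ and exits through $O(q)$. If $\e=-1$ it does the opposite.

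\subsection{Positions of a ball.}\label{ssec:positions}

Let $\{i,j\}=\{1,2\}$. The $i$-th handle will be attached along a contact embedding $\Psi:N_s\to O(q)$ of one of three kinds.
\begin{itemize}
\item $\Psi$ is \emph{at home} if $s\leq s_i-w_i$ and $\Psi$ is the inclusion into $N_{s_i}$.
\item $\Psi$ is \emph{parked} if it is the restriction of $\sigma_j\circ e_j$.
\item $\Psi$ is \emph{in transit} if $(s,s_i,w_i)$ equals $(3,4,1)$ or $(1,2,1)$, and $\Psi$ belongs to a fixed isotopy from the home position to the parked position.
\end{itemize}
The transit isotopies are provided by Lemma \ref{lem:isotopy} in the contact manifold
\[
O'=\big(\Int N_{s_i}\sm\Int\sigma_iB_i\big)\cup(O_0\sm B_0)\cup(E\sm\Int B_j).
\]
This manifold does not depend on $(s_j,w_j)$. It embeds in $O(q)$ by applying $\sigma_j$ to the last piece. Its image is disjoint from the ball of the $j$-th handle when that ball is at home.

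We must specify the formal classes of these four isotopies. Let $\mathcal E$ be the space of triples consisting of a parameter $q$ and two disjoint formal contact embeddings of balls $N_s$, $N_{s'}$ in $\Int O(q)\sm B_0$. The parameters $(q,s,s')$ range over a convex set. Up to a contractible choice, a formal embedding of a ball is a unitary frame of the contact structure at a point. The manifold $\Int O(q)\sm B_0$ is simply connected of dimension at least three. Its contact structure has $c_1=0$, since its second homology is either zero or generated by spheres which bound contact balls. Hence $\pi_1\mathcal E=\pi_1U(n-1)^2=\Z^2$, with one factor for each ball.

Consider the following loop in $\mathcal E$. Start with both balls at home. Park the first ball by its transit $(3,4,1)$, vary the parameters, and bring it home by its transit $(1,2,1)$. Then do the same with the second ball. The class of this loop does not depend on how the parameters are varied, because the constraints on them in each phase are convex. Changing the formal class of one transit of the $i$-th ball changes the $i$-th coordinate of this class arbitrarily. \emph{We fix the transits so that the loop is contractible.}

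\begin{lem}\label{lem:cost}
There is a constant $C>1$, depending only on $\Pi$, the embeddings into $E$ and the four transits, such that $\Psi_*(v^\e a_X)$ satisfies the inequalities \eqref{eq:b} on the image of $\Psi$ in each of the following cases:
\begin{enumerate}
\item $\Psi$ is at home and $v>u_i$;
\item $\Psi$ is parked and $v>Cu_j$;
\item $\Psi$ is in transit, $v>C\max(u_1,u_2)$, and $m$ is a suitable solution of \eqref{eq:m}.
\end{enumerate}
When $\e=-1$, we assume in cases (2) and (3) that $w_j\geq1/2$.
\end{lem}

\begin{proof}
Case (1) is the definition of $\prec$. In the other cases \eqref{eq:squeeze} gives $\sigma_j^*a_X\prec3^\e a_X$, for either sign. Case (2) follows, since $e_j$ is fixed.

In case (3), $\sigma_i$ preserves $a_X$. So \eqref{eq:m} holds with $m=C_0\max(u_1,u_2)$, for a fixed constant $C_0$. On $O'$, all the forms on the left in \eqref{eq:b} are then $\prec\max(u_1,u_2)^\e a'$, for a fixed contact form $a'$. We conclude by compactness of the transit isotopy.
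\end{proof}

\subsection{Gluing the boxes.}

Put $L=2C$ and $K=3CL$. Fix distinct points $z_1,z_2\in S^1$. Fix positive functions $\psi_i$ on $S^1$, with $\psi_i=K$ near $z_i$ and $\psi_i=1$ near $z_j$. Set $\p_i=\psi_i^\e$. These functions do not depend on $h$.

Let $h$ be small. Near $z_i$ we use the coordinate $\tau=(z-z_i)/(hK^\e)$, in which $g_i$ is the translation $\tau\mapsto\tau+1$. When discussing the $i$-th handle we write $z^-=g_i^{-1}(z)$. All the choices below are subject to convex conditions, and we make them smoothly in $h$.

Choose functions $s_i:S^1\to[1,4]$ and $k_i:S^1\to[1,2L^2]$ with the constant values
\[
\begin{array}{c|cccc}
 & |\tau+1|\leq\frac14 & |\tau|\leq\frac14 & |\tau-1|\leq\frac14 & |\tau-2|\leq\frac14\\[2pt] \hline
s_i & 3 & 4 & 1 & 2\\
k_i & L & 1 & 2L^2 & 2L
\end{array}
\]
and with $s_i'>0$ and $k_i'<0$ on the rest of the circle, except on $\frac14\leq\tau\leq\frac34$. Let $I_i$ be the arc $-\frac18\leq\tau\leq\frac{17}8$. We call its subarcs $|\tau|\leq\frac18$ and $|\tau-2|\leq\frac18$ the \emph{windows}. For $z\notin I_i$ we have
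\begin{equation}\label{eq:monotone}
s_i(z^-)<s_i(z),\qquad k_i(z^-)>k_i(z).
\end{equation}
If $\e=-1$, the arc $I_j$ has length less than $h$, so $g_i^{-1}(I_j)=I_j-h$ is disjoint from $I_j$. In this case we also require $s_i<\frac94$ on $I_j-h$, and $s_i>\frac{11}4$ on $I_j$.

We can now choose $w_i:S^1\to(0,1]$ such that:
\begin{itemize}
\item $w_i(z)\leq s_i(z)-s_i(z^-)$ for $z\notin I_i$;
\item $w_i=1$ on the windows of $I_i$;
\item $w_i\geq\frac12$ on $I_j$ if $\e=-1$.
\end{itemize}
This defines $q(z)$. Let $\Psi_i(z):N_{s_i(z^-)}\to O(q(z))$ be at home for $z\notin I_i$. On $I_i$ it follows the transit $(3,4,1)$ in the first window, is parked between the windows, and follows the transit $(1,2,1)$ backward in the second window. Since $I_1\cap I_2=\varnothing$, the two balls are always disjoint. Put
\[
u_i(z)=\psi_i(z)\,k_i(z),\qquad v_i(z)=\psi_i(z)\,k_i(z^-).
\]

We check the hypotheses of Lemma \ref{lem:cost}. Outside $I_i$ we have $v_i>u_i$, by \eqref{eq:monotone}. On $I_i$ we have $u_j=k_j\leq2L$ and $v_i\geq K$, so $v_i>Cu_j$. On the windows we have moreover $v_i=Lu_i>Cu_i$. Using partitions of unity, we can therefore choose $m(z)$ and then $b_z$, smoothly in $(h,z)$, so that
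\[
\Psi_i(z)^*b_z=v_i(z)^\e a_X,\qquad i=1,2 .
\]
This gives a family of boxes $P_z$.

For every $z$, glue the face $N_{s_i(z)}$ of $P_z$ to the box $P_{g_i(z)}$ by the embedding $\Psi_i(g_i(z))$. Since $g_i$ preserves $\p_i\dd_z$, we have $g_i'(z)=\p_i(g_i(z))/\p_i(z)$. Hence
\[
g_i'(z)\,u_i(z)^\e=\big(\psi_i(g_i(z))\,k_i(z)\big)^\e=v_i(g_i(z))^\e .
\]
So the forms match according to \eqref{eq:gauge}, and the Liouville flow extends the identification to collars.

We obtain a compact foliated manifold $W_h$ with a Liouville form. Its boundary is the unglued part of the faces $O(q(z))$. It has corners along the boundaries of the glued balls, where the Liouville field is transverse in the same sense to both adjacent faces. After rounding these corners, $\dd W_h$ is convex if $\e=1$ and concave if $\e=-1$.

\begin{proof}[Proof of Proposition \ref{prop:block}]
The data $(q,\Psi_1,\Psi_2)$ define a map $(0,h_0]\x S^1\to\mathcal E$. It is null-homotopic, by the choice made in Section \ref{ssec:positions}. We can perform the null-homotopy by first making the functions $s_i$ and $w_i$ constant, and then moving the embeddings.

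By isotopy extension, the boxes can therefore be identified with one fixed ball, in such a way that the two faces, the two embeddings and $B_0$ are independent of $(h,z)$. Gluing two pairs of discs in this ball gives $V$. So $W_h$ is the suspension of $(g_1,g_2)$ over $V$. In other words it is $V\x S^1$ with the foliation \eqref{eq:susp}, and the identification is smooth in $h$.

The null-homotopy is through formal contact embeddings. It therefore also deforms the formal structure of $W_h$, relative to $B_0\x S^1$, into one pulled back from $V$. The latter is homotopic to $\omega_V$, because $V$ retracts to a graph and $SO(2n)/U(n)$ is simply connected.

On the boundary $Y\x S^1$, the family $B_0\x S^1$ meets every leaf, so it is an overtwisted basis. By Theorem \ref{thm:BEM}(1) and (3), the family of leafwise contact structures on the boundary is homotopic to the pullback of a fixed overtwisted structure on $Y$. By Theorem \ref{thm:BEM}(1), it is then homotopic to the pullback of $\ker a$. We choose these homotopies in the formal classes given by the previous paragraph.

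Finally, add a collar $Y\x[0,1]\x S^1$ carrying the pair
\[
\Big(dz-h\,\chi(r)\big(\p_1\theta_1+\p_2\theta_2\big),\ e^ra\Big).
\]
Here $r$ increases in the direction of the coorientation of $Y$. The function $\chi$ equals $1$ near the end attached to $W_h$, and $0$ near the free end. This is a Liouville family by Lemma \ref{lem:hole}, and Lemma \ref{lem:glue} glues it to $W_h$. The result is a virtual Liouville structure on $\ker dz$, with $\gamma=-\chi\sum\p_i\theta_i$. The formal structure on the collar is the constant one, as one sees by letting $h$ tend to $0$ in Lemma \ref{lem:hole}. So the total formal class is that of $\omega_V$.
\end{proof}

\section{Existence of contact deformations}\label{sec:proof}

The two blocks remove all the hypotheses on the boundary from Theorem \ref{thm:EM}.

\begin{prop}\label{prop:product}
Let $(Q^{2n},\omega)$ be a connected almost symplectic cobordism between closed contact manifolds, which may be tight or empty. Then $\omega$ is realizable on $(Q\x S^1,\ker dz)$.
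\end{prop}

\begin{proof}
Embed two disjoint copies of $V$ in a ball in $\Int Q$. Homotope $\omega$ so that it equals $\omega_V$ on them, once with each sign $\e$. Their complement is a connected almost symplectic cobordism with an overtwisted component at each end. Theorem \ref{thm:EM} makes it Liouville. Multiply by $S^1$ and glue in the blocks of Proposition \ref{prop:block}.
\end{proof}

Away from the blocks, we can normalize this structure to be a Liouville form independent of $h$ and $z$. By Lemma \ref{lem:arc}, we can therefore drill it along a given arc from $\dd_-Q$ to $\dd_+Q$.

\begin{prop}\label{prop:collar}
Let $Y^{2n-1}$ be closed and connected, and let $T=Y\x S^1$ carry a foliation transverse to the circle factor. Let $\xi_r$, $r\in[0,1]$, be a path of leafwise almost contact structures, with $\xi_0$ and $\xi_1$ contact. Then the corresponding formal structure on $T\x[0,1]$ is realizable.
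\end{prop}

\begin{proof}
The transversal $\{y\}\x S^1$ meets every leaf. Choose unitary frames of $\xi_r$ along it, depending continuously on $r$. By Darboux's theorem with parameters, the frames at $r=0$ and $r=1$ extend to foliated tubular neighborhoods $D\x S^1$ in which $\xi_0$, respectively $\xi_1$, is standard. The path of frames gives a leafwise isotopy between these neighborhoods. After a leafwise diffeomorphism of $T\x[0,1]$ and a homotopy, we may thus assume that $\xi_r$ is standard on $D\x S^1$ for all $r$.

Apply Proposition \ref{prop:product} to $S^{2n-1}\x[0,1]$, with the standard structure at the bottom and a formally homotopic overtwisted structure at the top. Drill along a vertical arc which avoids an overtwisted ball. Any framing of the arc can be undone by a path of rotations. So the result is $D'\x[0,1]\x S^1$ for a ball $D'$, with vertical Liouville field near $\dd D'$. Its formal structure is a path of almost contact structures on $D'$, independent of $z$ and fixed near $\dd D'$, from a standard ball to an overtwisted one.

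Embed the standard ball $D'$ in $\Int D$. Over the complement of $D'\x S^1$ in $T$, extend the structure by the region between two graphs in the leafwise symplectization of $\xi_0$. This realizes a path from $\xi_0$ to a structure $\xi_0'$ which is overtwisted in $D$. The path is supported in $D\x S^1$, and there it is independent of $z$. Exchanging the two spheres, we realize in the same way a path from a structure $\xi_1'$, overtwisted in $D$, to $\xi_1$.

To recover the class of the path $\xi_r$, it remains to join $\xi_0'$ to $\xi_1'$ in a prescribed formal class. That class is represented by a path supported in $D\x S^1$ and independent of $z$, followed by a path which is constant on $D\x S^1$. Theorem \ref{thm:BEM}(1) makes the first a path of contact structures. Theorem \ref{thm:BEM}(3) does the same for the second, with an overtwisted basis in $D\x S^1$. Lemma \ref{lem:glue} completes the proof.
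\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A homotopy from $\xi$ to $T\FF$ carries the conformal symplectic structure of $\xi$ to a formal structure $\omega$ on $T\FF$. We show that $\omega$ is realizable.

Choose finitely many disjoint embedded closed transversals which together meet every leaf, and a parallel copy of each. They have disjoint foliated tubular neighborhoods $D^{2n}\x S^1$. Let $W$ be the complement of these tubes. Let $\dd_-W$ be the boundary of the original tubes, and $\dd_+W$ the boundary of the copies. The foliation of $W$ is taut, and each of its leaves meets both $\dd_-W$ and $\dd_+W$.

Since $SO(2n)/U(n)$ is simply connected, we can homotope $\omega$ to be independent of $z$ on the tubes. By Theorem \ref{thm:BEM}(1), we can also arrange that it induces contact structures on their boundaries. Next apply Theorem \ref{thm:BM} to $W$ with a boundary collar removed, and absorb in the collar the homotopy which it provides.

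Now $\omega$ is realizable on the smaller copy of $W$. It is realizable on the collars by Proposition \ref{prop:collar}, and on the tubes by Proposition \ref{prop:product}. Gluing these pieces in the order of the flow shows that $\omega$ is realizable on $M$. Lemma \ref{lem:deform} gives a contact deformation of $\FF$ in the almost contact class of $\xi$.

By Gray's theorem, the structures $\ker(\alpha_h+\delta\mu_h)$ with $0<\delta\leq\delta_0(h)$ are all isotopic. We claim that they are overtwisted. Fix $h$. In the part of the collar of a block where $\chi=0$, there is a region $Y\x[r_0,r_1]\x S^1$ with contact form $dz+\delta ce^ra$, for some $c>0$. This form is proportional to $a+(\delta c)^{-1}e^{-r}dz$. The second term is a primitive of an area form on the annulus, and the total area tends to infinity as $\delta\to0$. Changing the primitive by an exact form amounts to flowing along the Reeb field of $a$. So for small $\delta$ the region contains $Y\x D^2_R$ with $R$ large, and the claim follows from Theorem \ref{thm:CMP}.

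By Theorem \ref{thm:BEM}(1), the deformation can be continued through contact structures until it reaches $\xi$.
\end{proof}

If $\FF$ is not taut, the closed transversals used above do not exist. We create them by one more use of Lemma \ref{lem:hole}. Prolonging a hole along a transversal is an idea borrowed from the worm galleries of \cite{Me}.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $H\cong S^{2n-2}\x D^2$ be a tubular neighborhood of a round $(2n-2)$-sphere in $\Int D^{2n}$. Let $Y=\dd H$, cooriented inward, and let $Y\x[0,1]\subset H$ be a collar with $r=0$ on $\dd H$. Thicken a spanning disc of the sphere in the exterior of $H$. It meets $Y$ in a neck, to which we apply Lemma \ref{lem:neck} to get $a$ and $f$. Extend $f$ over the thickened disc, constant near its two faces, and over the collar independently of $r$. Then $\theta=df$, extended by zero, is a closed form on the union of the exterior and the collar. It vanishes near $\dd D^{2n}$, and has period $1$ on a meridian of $H$.

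Let $\chi$ be equal to $1$ outside $H$, a function of $r$ in the collar, and $0$ on the rest of $H$. We take it constant near both ends of the collar. Let $\p(z)\geq0$ be positive exactly on $(-1,1)$. Choose finitely many disjoint foliation charts $D^{2n}\x[-2,2]$ whose middle parts $D^{2n}\x(-1,1)$ meet every leaf. For $\kappa>0$, let
\[
\zeta_\kappa=\ker\big(dz-\kappa\,\p(z)\,\chi\,\theta\big)
\]
in each chart, and $\zeta_\kappa=T\FF$ elsewhere. Then $\zeta_\kappa\to T\FF$ in $C^\infty$ as $\kappa\to0$. As in the previous proof, it suffices to show that $\omega$ is realizable on $\zeta_\kappa$ for each small $\kappa$.

Let $M^\circ$ be the complement of the sets $H\x[-1,1]$. It is connected, and on it $\zeta_\kappa$ is a foliation $\FF_\kappa$. In the $k$-th chart, let $\Omega_k=(\Int D^{2n}\sm H)\x(-1,1)$.

\emph{Every leaf of $\FF_\kappa$ meets some $\Omega_k$.} From a point outside these sets, follow a path in a leaf of $\FF$ until it first reaches a plaque with $|z|<1$. The path can be diverted around the sets $H\x\{\pm1\}$, because $D^{2n}\sm H$ is connected. It then lies in a leaf of $\FF_\kappa$.

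\emph{Any two points of $M^\circ$ are joined by a positive transversal of $\FF_\kappa$.} The set $A$ of endpoints of positive transversals starting at a given point is open, non-empty and saturated. On $\Omega_k$ the foliation is the suspension of a diffeomorphism of $(-1,1)$ without fixed points. So one can descend arbitrarily far along a leaf, and any two points of $\Omega_k$ are joined by a positive transversal. Hence each $\Omega_k$ is contained in $A$ or disjoint from it. The frontier of $A$ is thus a saturated set missing every $\Omega_k$. It is empty, and $A=M^\circ$.

In each chart, cone the core sphere of $H\x\{1\}$ to a point at height $3/2$, and that of $H\x\{-1\}$ to a point at height $-3/2$. Join the upper point to the lower one by a positive transversal in $M^\circ$. By general position, these arcs are embedded and disjoint from each other, and their interiors miss the cones, which have codimension two. Replace each arc and the tips of its cones by a family of small round spheres in the leaves, and thicken along the leaves.

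This extends each $H\x[-1,1]$ to an embedded copy of $H\x S^1$, for a circle of suitable length. On it $\zeta_\kappa$ is given by the same formula as before, with $\p$ extended by zero. By construction, the framed core $S^{2n-2}\x S^1$ extends to a map $D^{2n}\x S^1\to M$ covered by an isomorphism of $TD^{2n}$ with $\zeta_\kappa$. So $\omega$ is homotopic on $H\x S^1$ to the constant structure $\omega_0$. We may therefore assume that $\omega$ is independent of $z$ there, and equal to $d(e^ra)$ on the collar. It is then realizable on $H\x S^1$, with concave boundary: use Lemma \ref{lem:hole} on the collar, and Proposition \ref{prop:product} on the rest.

Fix $y\in Y$ outside the support of $\theta$. Push each transversal $\{y\}\x S^1$ slightly out of $H\x S^1$, and take a thin foliated tube around it. Let $W$ be the complement of these tubes and of the sets $H\x S^1$. Let $\dd_-W$ be the boundary of the tubes, and $\dd_+W$ the union of the hypersurfaces $Y\x S^1$.

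Every leaf of $\FF_\kappa$ meets some $\Omega_k$, and so reaches $Y\x(-1,1)$. Hence every leaf of $W$ meets $\dd W$. Every leaf of $Y\x S^1$ meets $\{y\}\x S^1$, and short leafwise arcs join this transversal to the neighboring tube. It follows that every leaf of $W$ meets both $\dd_-W$ and $\dd_+W$. Further parallel copies of these transversals show that the foliation of $W$ is taut.

We conclude as in the proof of Theorem \ref{thm:main}. Apply Theorem \ref{thm:BM} to $W$, Proposition \ref{prop:collar} to the collars of $\dd W$, and Proposition \ref{prop:product} to the tubes. Gluing shows that $\omega$ is realizable on $\zeta_\kappa$. By Lemma \ref{lem:deform}, $\zeta_\kappa$ is a $C^\infty$ limit of contact structures in the almost contact class of $\xi$. They are overtwisted by the same argument as before, and hence isotopic to $\xi$.
\end{proof}

\begin{thebibliography}{CMP}

\bibitem[AW]{AW} S. Altschuler and L. Wu, \emph{On deforming confoliations}, J. Differential Geom. 54 (2000).

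\bibitem[Ba]{Ba} A. Banyaga, \emph{Some properties of locally conformal symplectic structures}, Comment. Math. Helv. 77 (2002).

\bibitem[BCS]{BCS} M. Bertelson, P. Chakravarthy and S. Sandon, \emph{Non-squeezing and other global rigidity results in locally conformal symplectic geometry}, arXiv:2511.16329.

\bibitem[BM]{BM} M. Bertelson and G. Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, J. Symplectic Geom. 22 (2024); arXiv:2107.08839.

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[CG]{CG} R. Cardona and F. Gironella, \emph{Fillability obstructions for high-dimensional confoliations}, arXiv:2410.06918.

\bibitem[CMP]{CMP} R. Casals, E. Murphy and F. Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

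\bibitem[CM]{CM} B. Chantraine and E. Murphy, \emph{Conformal symplectic geometry of cotangent bundles}, J. Symplectic Geom. 17 (2019).

\bibitem[EM]{EM} Y. Eliashberg and E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023).

\bibitem[ET]{ET} Y. Eliashberg and W. Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem[GT]{GT} F. Gironella and L. Toussaint, \emph{Existence of conformal symplectic foliations on closed manifolds}, arXiv:2111.00550.

\bibitem[GY]{GY} F. Gironella and S. Yu, \emph{On some rigidity results for high-dimensional confoliations}, arXiv:2610.13927.

\bibitem[Gi]{Gi} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem[Me]{Me} G. Meigniez, \emph{Regularization and minimization of codimension-one Haefliger structures}, J. Differential Geom. 107 (2017).

\bibitem[Th]{Th} W. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. 104 (1976).

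\bibitem[Va]{Va} I. Vaisman, \emph{Locally conformal symplectic manifolds}, Internat. J. Math. Math. Sci. 8 (1985).

\bibitem[Vo]{Vo} T. Vogel, \emph{On the uniqueness of the contact structure approximating a foliation}, Geom. Topol. 20 (2016).

\end{thebibliography}
\end{document}
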